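\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\CP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{The torsion order of quartic fivefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the torsion order of a very general quartic fourfold or fivefold in characteristic $0$ or $3$ is divisible by $6$. Over an algebraically closed field, its diagonal therefore decomposes with coefficients in a ring $\Lambda$ if and only if $6$ is invertible in $\Lambda$. This strengthens a theorem of Pavic--Schreieder, whose obstruction concerns the prime $2$. We also give explicit examples over $\Q$. The prime $3$ is detected by a two-form on an affine fivefold in characteristic $3$, which appears when a quartic approaches a cone over the tangent surface of a twisted cubic.
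\end{abstract}

\maketitle

\section{Introduction}

The torsion order $\Tor(X)$ of a smooth projective variety $X$ is the least positive integer $e$ for which $e\cdot\Delta_X$ admits a decomposition, see Section \ref{subsec:Tor}. It is a stable birational invariant, and it satisfies
\begin{align*}
X\text{ is retract rational}\quad&\Longrightarrow\quad \Tor(X)=1,\\
X\text{ has a unirational parametrization of degree }e\quad&\Longrightarrow\quad \Tor(X)\mid e .
\end{align*}
By an argument of Roitman, the torsion order of a smooth Fano hypersurface of degree $d$ divides $d!$, see \cite[Proposition 5.2]{CL}. For Fano quartics it is thus a divisor of $24$, and there are two primes at which the diagonal may fail to decompose.

Failure at the prime $2$ is now known in all dimensions. Using the degeneration method of Voisin \cite{voisin}, it was established for very general quartic threefolds by Colliot-Th\'el\`ene--Pirutka \cite{CTP} and for fourfolds by Totaro \cite{totaro}. Very general quartic fivefolds are stably irrational in characteristic zero by Nicaise--Ottem \cite{NO}, and Pavic--Schreieder \cite{PS} proved that they have no decomposition of the diagonal in characteristic different from $2$. Sixfolds were treated by Ottem \cite{ottem}. After Hotchkiss \cite{hotchkiss} had settled all degrees $d\geq5$, quartics of arbitrary dimension were handled by B\"ohning--Graf von Bothmer--Pirutka--Zhang \cite{BBPZ} and, in characteristic $2$, by Liang--Xu \cite{LX}.

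The known lower bounds for torsion orders do not reach the prime $3$ for quartics. For very general hypersurfaces of dimension $n\geq 3$, divisibility by $3$ follows from \cite[Theorem 8.2]{CL} if $d\geq3\lceil (n+2)/4\rceil$, and from \cite[Theorem 1.1]{Sch-torsion} if $d\geq\log_2n+3$. The refinement in \cite[Theorem 7.1]{LS} also needs $d\geq5$. In this paper we show that both primes occur for quartic fivefolds.

\begin{theorem}\label{thm:main}
Let $k$ be an uncountable field of characteristic $0$ or $3$. The torsion order of a very general quartic $X\subset\CP^6_k$ is divisible by $6$. The same holds for a very general quartic in $\CP^5_k$.
\end{theorem}

Hence $\Tor(X)\in\{6,12,24\}$. This determines the odd part of the torsion order, and it determines all coefficient rings for which the theorem of Pavic--Schreieder holds.

\begin{corollary}\label{cor:main}
Let $X$ be as in Theorem \ref{thm:main}, with $k$ algebraically closed.
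\begin{enumerate}
\item For a commutative ring $\Lambda$, the variety $X$ admits a decomposition of the diagonal with coefficients in $\Lambda$ if and only if $6\in\Lambda^\times$.
\item The degree of every unirational parametrization of $X$ is divisible by $6$.
\end{enumerate}
\end{corollary}

For general complex quartic fivefolds such parametrizations exist, as Morin showed, see \cite{CM}.

Our degenerations need no transcendental parameters, and so they also yield examples over $\Q$.

\begin{theorem}\label{thm:Q}
The integral polynomial \eqref{eq:example} below defines a smooth quartic $X\subset\CP^6_\Q$ with $6\mid\Tor(X_\C)$. The same divisibility holds for every smooth quartic with an integral equation that is congruent to \eqref{eq:example} modulo $2^3\cdot3^7$.
\end{theorem}

\subsection{Method}
We say that a differential form on a smooth variety $U$ vanishes at infinity if it has positive logarithmic order at all discrete valuations without centre on $U$, see Definition \ref{def:infinity}. Such forms give the following obstruction.

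\begin{theorem}\label{thm:method}
Let $R$ be a discrete valuation ring with fraction field $K$ and algebraically closed residue field of characteristic $p>0$. Let $\mathcal Y$ be a flat $R$-scheme of finite type with integral special fibre $Y$, whose generic fibre is an open subset of a smooth projective geometrically integral $K$-variety $X$. Assume that some smooth open subset $U\subset Y$ carries a nonzero regular $q$-form, $q\geq1$, which vanishes at infinity. Then $\Tor(X_{\overline K})$ is divisible by $p$ or infinite.
\end{theorem}

This criterion combines known ideas. Differential forms in characteristic $p$ were brought into the subject by Koll\'ar \cite{kollar}, and applied to the diagonal in \cite{totaro,CL}. Replacing a resolution of the special fibre by a vanishing condition is due to Schreieder \cite{Sch-JAMS}, and non-proper degenerations are used in \cite{LS,LZ}.

The new input is the special fibre
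$$
y^2=z^4+(t^8+t)z+w_0^3+tw_1^3+t^2w_2^3
$$
in characteristic $3$, with the form $dt\wedge dz/y$. If $w_1=w_2=0$, this is an inseparable triple cover of the kind considered by Koll\'ar. The variables $w_1,w_2$ raise the dimension by two without changing the degree of the form. Although the equation has degree nine, it is a limit of quartics. To see this we rescale the directions normal to a nonlinear subvariety, as in \cite{hotchkiss,BBPZ}. In those papers the result is a quadric bundle. Our subvariety is a cuspidal edge, and the cusp accounts for the terms $y^2$ and $w_0^3$.

\begin{remark}
We do not determine which of the values $6$, $12$ and $24$ occurs. We also do not know whether $3$ divides the torsion order of very general quartics of dimension at least six, or of quartic fivefolds in positive characteristic different from $3$. Our construction stops in dimension five, because $1,t,t^2$ is already a basis of $\overline{\F}_3(t)$ over its subfield of cubes.
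\end{remark}

\section{Notation and conventions}

\subsection{Conventions}
Schemes are assumed to be separated, and varieties to be integral. The letter $\kappa$ always denotes an algebraically closed field of positive characteristic, and differential forms on $\kappa$-schemes are taken relative to $\kappa$. A hypersurface is very general if it lies over the generic point of the parameter space of hypersurfaces over the prime field. This excludes countably many proper closed subsets.

\subsection{Torsion order}\label{subsec:Tor}
For a $k$-variety $V$, let $\delta_V\in\CH_0(V_{k(V)})$ be the class of the point given by the diagonal. Let $X$ be a smooth projective geometrically integral $k$-variety. The torsion order $\Tor(X)$ is the order of $\delta_X$ in the cokernel of $\CH_0(X)\to\CH_0(X_{k(X)})$. By localization, $\Tor(X)$ divides a positive integer $e$ if and only if
\begin{equation}\label{eq:decomposition}
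e\cdot\Delta_X=z\times X+Z\in\CH_{\dim X}(X\times X),
\end{equation}
for a zero-cycle $z$ and a cycle $Z$ supported on $X\times D$, with $D\subsetneq X$ closed. We say that $X$ admits a decomposition of the diagonal with coefficients in $\Lambda$ if $\delta_X$ vanishes after tensoring the above cokernel with $\Lambda$.

We use two standard properties, see \cite{CL}. First, $\Tor(X_{k'})$ divides $\Tor(X)$ for any field extension $k'/k$, with equality if $k$ is algebraically closed. Secondly, in a smooth projective family over an integral base, the torsion order of any geometric fibre divides that of the geometric generic fibre. Hence, if $X$ is a very general hypersurface and $X'$ is a smooth hypersurface of the same degree and dimension over a field $K$ of the same characteristic, then
\begin{equation}\label{eq:very-general}
\Tor(X'_{\overline K})\mid\Tor(X).
\end{equation}

\subsection{The order of a differential form}
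A geometric dvr is a discrete valuation ring $\OO$ that is a localization of a finitely generated $\kappa$-algebra. Let $E$ be its fraction field, $v$ its valuation and $\pi$ a uniformizer. Since $\kappa$ is perfect, $\OO$ is the local ring of a smooth variety along a smooth divisor. Thus $\Omega^1_\OO$ has a basis of the form $d\pi,da_2,\dots,da_r$, and
$$
M:=\Omega^1_\OO+\OO\cdot\frac{d\pi}{\pi}\subset\Omega^1_E
$$
has the basis $d\pi/\pi,da_2,\dots,da_r$. For $\omega\in\Omega^q_E$ we put
$$
v(\omega):=\sup\{j\in\Z\mid\omega\in\pi^j\textstyle\bigwedge^qM\}\in\Z\cup\{\infty\}.
$$
This is the usual logarithmic order; compare the K\"ahler seminorm of \cite{temkin}.

\begin{lemma}\label{lem:order}
Let $a\in E$, let $c\in\kappa$, and let $\omega,\omega'$ be differential forms over $E$.
\begin{enumerate}
\item We have $v(a\omega)=v(a)+v(\omega)$ and $v(\omega\wedge\omega')\geq v(\omega)+v(\omega')$. If the forms have the same degree, then $v(\omega+\omega')\geq\min(v(\omega),v(\omega'))$.
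\item We have $v(da)\geq v(a-c)$.
\item If $\omega\in\Omega^q_\OO$, then $v(\omega)\geq0$. If $\omega\in\Omega^q_E$ has $v(\omega)>0$, then $\omega$ lies in $\Omega^q_\OO$ and restricts to zero in $\Omega^q_{\OO/\pi}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item is immediate. For the second we may assume $a\neq c$ and write $a-c=\pi^ju$ with a unit $u$. Then $da=\pi^j(ju\,d\pi/\pi+du)$. The third follows from $\Omega^1_\OO\subset M$ and $\pi\bigwedge^qM=\pi\Omega^q_\OO+d\pi\wedge\Omega^{q-1}_\OO$.
\end{proof}

\subsection{Transfers}
The presheaf $V\mapsto H^0(V,\Omega^q_V)$ on smooth $\kappa$-schemes has transfers, see \cite{CR} and R\"ulling's appendix \cite[Theorem A.4.1]{KSY}. That is, each finite correspondence $\gamma$ from $S$ to $V$ induces a homomorphism
$$
\gamma^\ast:H^0(V,\Omega^q_V)\longrightarrow H^0(S,\Omega^q_S).
$$
These maps are additive in $\gamma$ and compatible with composition, and the graph of a morphism acts by pullback.

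Let $L/\kappa$ be a finitely generated field extension. A zero-cycle $\gamma$ on $V_L$ spreads out to a finite correspondence from a smooth model $S$ of $L$ to $V$. For a regular $q$-form $\omega$ on $V$ we thus get an element
$$
\langle\gamma,\omega\rangle:=\gamma^\ast\omega\in\Omega^q_L .
$$
Similarly, a finite extension $L'/L$ spreads out to a finite morphism of smooth models, whose transposed graph induces a map $\Tr_{L'/L}:\Omega^q_{L'}\to\Omega^q_L$. If $\xi\in V(L')$, and if $[\xi]$ denotes the pushforward of the fundamental cycle along $\Spec L'\to V_L$, then compatibility with composition gives
\begin{equation}\label{eq:trace}
\langle[\xi],\omega\rangle=\Tr_{L'/L}(\xi^\ast\omega).
\end{equation}

\section{An obstruction from differential forms}

\subsection{Zero-cycles on the special fibre}

\begin{definition}\label{def:infinity}
Let $U$ be a smooth $\kappa$-variety. A form $\eta\in H^0(U,\Omega^q_U)$ vanishes at infinity if, for every geometric dvr $\OO$ with fraction field $E$ and every $\xi\in U(E)$ that does not lie in $U(\OO)$, we have $v(\xi^\ast\eta)>0$.
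\end{definition}

Here $\xi$ is not required to be dominant. In particular, the property is preserved under restriction to smooth closed subvarieties.

We need the following well-known reciprocity law.

\begin{lemma}\label{lem:reciprocity}
Let $C$ be a regular integral projective curve over a finitely generated extension $L$ of $\kappa$. For $\omega\in H^0(C,\Omega^q_{C/\kappa})$ and $f\in L(C)^\times$, we have
$$
\sum_{P\in C}\operatorname{ord}_P(f)\cdot\Tr_{L(P)/L}(\omega|_P)=0\in\Omega^q_L .
$$
\end{lemma}

\begin{proof}
We may assume that $f$ defines a finite flat morphism $C\to\CP^1_L$, since otherwise its divisor is zero. We spread it out to a finite flat morphism $f:\mathcal C\to S\times\CP^1$ over a smooth model $S$ of $L$. After shrinking $S$, the form $\omega$ extends to $\mathcal C$, and $\mathcal C$ is regular, hence smooth over $\kappa$.

Let $\gamma$ be the transposed graph of $f$. Every regular form on $S\times\CP^1$ is pulled back from $S$. Hence $\gamma^\ast\omega$ has the same pullback along the two sections $i_0,i_\infty:S\to S\times\CP^1$. As $f$ is flat, the generic fibre of the correspondence $\gamma\circ i_0-\gamma\circ i_\infty$ is $\operatorname{div}(f)$. The claim now follows from \eqref{eq:trace}.
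\end{proof}

\begin{proposition}\label{prop:pairing}
Assume that $\eta\in H^0(U,\Omega^q_U)$ vanishes at infinity. Then, for every finitely generated extension $L/\kappa$, pairing with $\eta$ induces a homomorphism
$$
\langle-,\eta\rangle:\CH_0(U_L)\longrightarrow\Omega^q_L .
$$
\end{proposition}

\begin{proof}
Let $\nu:C^\circ\to U_L$ be the normalization of an integral closed curve, and let $f$ be a nonzero rational function on $C^\circ$. We have to show that $\nu_\ast\operatorname{div}(f)$ pairs to zero with $\eta$. Let $C$ be the regular projective curve that contains $C^\circ$, and let $\omega$ be the pullback of $\eta$ along $C^\circ\to U$.

Let $P\in C\setminus C^\circ$. Since $\nu$ is finite, the morphism $\Spec L(C)\to U$ does not extend to the geometric dvr $\OO_{C,P}$. By Definition \ref{def:infinity} and Lemma \ref{lem:order}, $\omega$ is regular at $P$ and $\omega|_P=0$. Together with \eqref{eq:trace}, this gives
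$$
\langle\nu_\ast\operatorname{div}(f),\eta\rangle=\sum_{P\in C}\operatorname{ord}_P(f)\cdot\Tr_{L(P)/L}(\omega|_P),
$$
which vanishes by Lemma \ref{lem:reciprocity}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:method}}

\begin{proof}[Proof of Theorem \ref{thm:method}]
Let $\kappa$ be the residue field of $R$, let $n=\dim X$, and assume that $e=\Tor(X_{\overline K})$ is finite. We replace $R$ by its completion, and then by its integral closure in a finite extension of the fraction field. This does not change $Y$, and it allows us to assume that \eqref{eq:decomposition} holds over $K$, with $z$ a linear combination of $K$-points.

We restrict this identity to $\mathcal Y_K\times\mathcal Y_K$ and apply the specialization map of $\mathcal Y\times_R\mathcal Y$, see \cite[\S20.3]{fulton}. This map sends a subvariety to the special fibre of its closure, and it does not require properness. We obtain
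$$
e\cdot\Delta_Y=z_0\times Y+Z_0\in\CH_n(Y\times Y).
$$
Here $z_0$ is a zero-cycle on $Y$, and $Z_0$ is supported on $Y\times D_0$, where $D_0$ is the special fibre of the closure of $D\cap\mathcal Y_K$ in $\mathcal Y$. In particular, $\dim D_0<n$.

Put $L=\kappa(Y)$. Restriction to $U\times\Spec L$ gives $e\cdot\delta_U=(z_0|_U)_L$ in $\CH_0(U_L)$. Since $q\geq1$, the form $\eta$ pulls back to zero on each $\kappa$-point of $U$. Proposition \ref{prop:pairing} therefore yields
$$
e\cdot\eta=\langle e\cdot\delta_U,\eta\rangle=0\in\Omega^q_L .
$$
As $\eta\neq0$, we conclude that $p$ divides $e$.
\end{proof}

\section{Very general quartic fivefolds have torsion order divisible by six}

\subsection{Overview}
We use affine coordinates $x_1,\dots,x_6$ on $\CP^6$. For $p=3$ and $p=2$ we write down a quartic polynomial $D_p$ that is singular in codimension one, and we perturb it by a small multiple of a second quartic $G_p$. A polynomial change of coordinates over the fraction field then produces a new affine model, whose special fibre $Y_p$ has a smooth open subset with a form that vanishes at infinity.

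The main step is Proposition \ref{prop:three}, which treats $p=3$. We include the case $p=2$ in order to obtain both primes on one quartic over $\Q$. It also makes the proof for fivefolds in characteristic zero independent of the degeneration in \cite{PS}.

\subsection{A family in residue characteristic three}\label{subsec:three}
Consider the quartic polynomials
\begin{align*}
D_3&:=x_3^2-6x_1x_2x_3+4x_1^3x_3+4x_2^3-3x_1^2x_2^2,\\
G_3&:=x_4^4+(x_2x_3^2+x_1)x_4+x_1x_5^3+x_2x_6^3 .
\end{align*}
The first is the classical equation of the tangent surface of the twisted cubic $(t,t^2,t^3)$. Its cuspidal edge is visible in the identity
\begin{equation}\label{eq:cusp}
D_3=(x_3-3x_1x_2+2x_1^3)^2-4(x_1^2-x_2)^3 .
\end{equation}
Let $\kappa$ have characteristic $3$, put $g(t):=t^8+t$, and define
\begin{equation}\label{eq:Y3}
Y_3:=\{y^2=z^4+g(t)z+w_0^3+tw_1^3+t^2w_2^3\}\subset\A^6_\kappa .
\end{equation}
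The right hand side has degree three in $w_0$. Hence it is not a square, and $Y_3$ is integral.

\begin{lemma}\label{lem:family3}
Let $R$ be a dvr with residue field $\kappa$ and fraction field $K$. Let $\epsilon\neq0$ be an element of the maximal ideal, and let $F\in R[x_1,\dots,x_6]$ satisfy
$$
F\equiv D_3-\epsilon^6G_3\mod\epsilon^7 .
$$
Then there is a flat $R$-scheme of finite type with generic fibre $\{F=0\}\subset\A^6_K$ and special fibre $Y_3$.
\end{lemma}

\begin{proof}
The substitution
$$
(x_1,\dots,x_6)=(t,\ t^2-\epsilon^2w_0,\ t^3-3\epsilon^2tw_0+\epsilon^3y,\ z,\ w_1,\ w_2)
$$
is an automorphism of $\A^6_K$. By \eqref{eq:cusp}, it turns $D_3$ into $\epsilon^6(y^2-4w_0^3)$. Hence $\epsilon^{-6}F$ becomes a polynomial with coefficients in $R$, whose reduction is
$$
y^2-w_0^3-G_3(t,t^2,t^3,z,w_1,w_2).
$$
This is the equation of $Y_3$. Since it is nonzero, the hypersurface in $\A^6_R$ defined by $\epsilon^{-6}F$ is flat over $R$.
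\end{proof}

We have $g'=1-t^7$, which has simple roots. The partial derivatives of the right hand side of \eqref{eq:Y3} with respect to $z$ and $t$ are
$$
A:=z^3+g,\qquad B:=g'z+w_1^3-tw_2^3 ,
$$
and those with respect to the $w_i$ vanish. The smooth locus of $Y_3$ is therefore
$$
U_3=Y_3\setminus\{y=A=B=0\},
$$
and on it we have $y\,dy+A\,dz+B\,dt=0$. Wedging this relation with $dt$ and with $dz$, we find that $\eta:=dt\wedge dz/y$ satisfies
\begin{equation}\label{eq:eta}
y\,\eta=dt\wedge dz,\qquad A\,\eta=dy\wedge dt,\qquad B\,\eta=dz\wedge dy .
\end{equation}
Thus $\eta$ is regular on $U_3$. It is nonzero, because $\kappa(Y_3)$ is a finite separable extension of $\kappa(t,z,w_0,w_1,w_2)$. We also record that
\begin{equation}\label{eq:dAdB}
dA=g'\,dt,\qquad dB=(g''z-w_2^3)\,dt+g'\,dz,\qquad dA\wedge dB=(g')^2\,y\,\eta .
\end{equation}

\begin{proposition}\label{prop:three}
The form $\eta$ on $U_3$ vanishes at infinity.
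\end{proposition}

\begin{proof}
Let $\OO$ be a geometric dvr with fraction field $E$, and let $\xi\in U_3(E)$. We denote functions and forms and their pullbacks along $\xi$ by the same letters, and we use Lemma \ref{lem:order} throughout. In the first three steps we assume
$$
v(t)\geq0\qquad\text{and}\qquad v(\eta)\leq0,
$$
and we prove that $\xi\in U_3(\OO)$.

\smallskip
\textbf{Step 1.} We derive four inequalities.

Put $\tau:=v(dt)$ and $\zeta:=v(dz)$, so that $\tau\geq0$ and $\zeta\geq v(z)$. Since $v(\eta)\leq0$, the identities \eqref{eq:eta} give
\begin{equation}\label{eq:three-inequalities}
v(y)\geq\tau+\zeta,\qquad v(A)\geq v(y)+\tau,\qquad v(B)\geq v(y)+\zeta .
\end{equation}
If $y=0$, then $A=B=0$, which is impossible on $U_3$. Hence $v(y)$ is finite, and so are $\tau$ and $\zeta$. The last identity in \eqref{eq:dAdB} gives
$$
2v(g')+v(y)\geq v(dA\wedge dB)\geq v(A)+v(B)\geq2v(y)+\tau+\zeta,
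$$
and therefore
\begin{equation}\label{eq:key}
2v(g')\geq v(y)+\tau+\zeta\geq2(\tau+\zeta).
\end{equation}

\smallskip
\textbf{Step 2.} We show that $v(z)\geq0$ and $v(g')=0$.

By \eqref{eq:three-inequalities}, $v(A)\geq2\tau+\zeta\geq v(z)$. If $v(z)$ were negative, then $A=z^3+g$ would have valuation $3v(z)<v(z)$. So $v(z)\geq0$. It follows that $\zeta$, $v(y)$ and $v(B)$ are nonnegative.

Suppose that $v(g')>0$. As the roots of the polynomial $g'$ are simple, one of them, say $a\in\kappa$, satisfies $v(t-a)=v(g')$. Hence $\tau\geq v(g')>0$, and \eqref{eq:three-inequalities} gives $v(A)>0$. Choose $b\in\kappa$ with $b^3=-g(a)$. Modulo the maximal ideal of $\OO$ we have $A\equiv(z-b)^3$, and so $\zeta\geq v(z-b)>0$. Now \eqref{eq:key} yields
$$
\tau\geq v(g')\geq\tau+\zeta>\tau,
$$
a contradiction. Since $g'\in\OO$, we get $v(g')=0$.

\smallskip
\textbf{Step 3.} We show that $\xi\in U_3(\OO)$.

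By Step 2 and \eqref{eq:key}, the nonnegative integers $v(y)$, $\tau$ and $\zeta$ are all zero. By \eqref{eq:dAdB}, the form
$$
(g''z-w_2^3)\,dt=dB-g'\,dz
$$
has nonnegative order. As $v(dt)=0$, this implies $w_2\in\OO$. Next, $B\in\OO$ implies $w_1\in\OO$, and the equation \eqref{eq:Y3} implies $w_0\in\OO$. All coordinates of $\xi$ thus lie in $\OO$, and $y$ is a unit. Hence $\xi\in U_3(\OO)$.

\smallskip
\textbf{Step 4.} We conclude.

Assume first that $v(t)\geq0$. By the previous steps, $v(\eta)>0$ whenever $\xi\notin U_3(\OO)$. If $\xi\in U_3(\OO)$, then $\eta\in\Omega^2_\OO$. In particular, $v(\eta)\geq0$ for all points with $v(t)\geq0$.

It remains to treat the case $v(t)<0$. The involution
$$
\sigma(t,z,y,w_0,w_1,w_2):=(t^{-1},\ t^{-3}z,\ t^{-6}y,\ t^{-4}w_0,\ t^{-3}w_2,\ t^{-3}w_1)
$$
multiplies the equation of $Y_3$ by $t^{-12}$, because $t^9g(t^{-1})=g(t)$. It therefore acts on $U_3\cap\{t\neq0\}$, and $\sigma^\ast\eta=-t\,\eta$. The first coordinate of $\sigma\circ\xi$ lies in $\OO$, so the previous paragraph gives $v(t\,\eta)\geq0$. Thus $v(\eta)\geq-v(t)>0$, which proves the proposition.
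\end{proof}

\subsection{A family in residue characteristic two}\label{subsec:two}
Let now $\kappa$ have characteristic $2$. We use a quadric bundle with monomial coefficients, modelled on the Pfister form constructions of \cite{HPT,Sch-JAMS}. Reference varieties for quartics in characteristic $2$ were constructed before in \cite{LX}. Put
\begin{align*}
D_2&:=(x_2-x_1^2)^2,\\
G_2&:=x_1x_3x_4x_5+x_3x_4x_5^2+x_1x_6^2+x_3^3+x_4^3+x_1x_2^2x_3+x_1x_4,
\end{align*}
and let $Y_2\subset\A^6_\kappa$ be the hypersurface
\begin{equation}\label{eq:Y2}
tz_1z_2u=z_1z_2u^2+w_0^2+tw_1^2+z_1^3+z_2^3+t^5z_1+tz_2 .
\end{equation}
It is integral, since the equation expresses $w_0^2$ as a polynomial in the other variables that is not a square.

\begin{lemma}\label{lem:family2}
Let $R$ be a dvr with residue field $\kappa$ and fraction field $K$. Let $\epsilon\neq0$ be an element of the maximal ideal, and let $F\in R[x_1,\dots,x_6]$ satisfy
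$$
F\equiv D_2+\epsilon^2G_2\mod\epsilon^3 .
$$
Then there is a flat $R$-scheme of finite type with generic fibre $\{F=0\}\subset\A^6_K$ and special fibre $Y_2$.
\end{lemma}

\begin{proof}
After the substitution $(x_1,\dots,x_6)=(t,\,t^2+\epsilon w_0,\,z_1,\,z_2,\,u,\,w_1)$, the polynomial $\epsilon^{-2}F$ has coefficients in $R$ and reduces to the equation of $Y_2$.
\end{proof}

Let $U_2:=Y_2\cap\{tz_1z_2\neq0\}$. Forgetting $u$ defines an \'etale morphism $U_2\to\A^5$. Hence $U_2$ is smooth, and
$$
\theta:=\frac{dt}{t}\wedge\frac{dz_1}{z_1}\wedge\frac{dz_2}{z_2}
$$
is a nonzero regular form on it.

\begin{proposition}\label{prop:two}
The form $\theta$ on $U_2$ vanishes at infinity.
\end{proposition}

\begin{proof}
Let $\OO$ be a geometric dvr with fraction field $E$, and let $\xi\in U_2(E)$ satisfy $v(\theta)\leq0$. We have to show that $\xi\in U_2(\OO)$.

The forms $dt/t$, $dz_1/z_1$ and $dz_2/z_2$ lie in the lattice $M$. By assumption they are linearly independent modulo $\pi M$, and so they are part of a basis. The corresponding elements of the dual basis define derivations $\partial_1,\partial_2,\partial_3$ of $E$ with $v(\partial_ia)\geq v(a)$ for all $a\in E$. On an element $c^2t^{m_1}z_1^{m_2}z_2^{m_3}$ with $c\in E$, the derivation $\partial_i$ acts as multiplication by $m_i$.

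The seven summands on the right of \eqref{eq:Y2} are of this shape, and their exponents $m\in(\Z/2)^3$ are pairwise distinct. The operator $\prod_i(\partial_i+m_i+1)$ fixes the summand with exponent $m$ and kills the others. It follows that each summand has valuation at least
$$
\mu:=v(tz_1z_2u).
$$
In particular $\mu$ is finite, as $z_1^3\neq0$. The first summand gives $v(u)\geq v(t)$, and hence $\mu\geq v(t^2z_1z_2)$. On the other hand,
$$
(z_1^3)^5\,(z_2^3)^7\,(t^5z_1)^9\,(tz_2)^3=(t^2z_1z_2)^{24},\qquad 5+7+9+3=24 .
$$
So the last four summands have valuation exactly $\mu$, that is,
$$
3v(z_1)=3v(z_2)=5v(t)+v(z_1)=v(t)+v(z_2)=\mu .
$$
This forces $v(t)=v(z_1)=v(z_2)=\mu=0$. Then $v(u)=0$, and the second and third summands show that $w_0,w_1\in\OO$. Hence $\xi\in U_2(\OO)$.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{thm:body}
Let $R$ be a dvr with fraction field $K$ and residue characteristic $p$, and let $\epsilon\neq0$ be an element of its maximal ideal. Let $X\subset\CP^6_K$ be a smooth quartic with affine equation $F\in R[x_1,\dots,x_6]$.
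\begin{enumerate}
\item\label{item:three} If $p=3$ and $F\equiv D_3-\epsilon^6G_3\bmod\epsilon^7$, then $3\mid\Tor(X_{\overline K})$.
\item\label{item:two} If $p=2$ and $F\equiv D_2+\epsilon^2G_2\bmod\epsilon^3$, then $2\mid\Tor(X_{\overline K})$.
\end{enumerate}
Item \eqref{item:three} also holds for smooth quartics in $\CP^5_K$, if one puts $x_6=0$ in $G_3$.
\end{theorem}

\begin{proof}
After an extension of dvr's we may assume that the residue field is algebraically closed. The torsion order is finite, as it divides $24$. We apply Theorem \ref{thm:method}. Its assumptions hold by Lemma \ref{lem:family3} and Proposition \ref{prop:three} in the first case, and by Lemma \ref{lem:family2} and Proposition \ref{prop:two} in the second.

For fourfolds, the substitution in Lemma \ref{lem:family3} with $x_6=w_2=0$ gives a flat model with the integral special fibre $Y_3\cap\{w_2=0\}$. Its smooth locus is the closed subvariety $U_3\cap\{w_2=0\}$ of $U_3$, and so the restriction of $\eta$ vanishes at infinity. This restriction is nonzero, because $y$ is separable over $\kappa(t,z,w_0,w_1)$. Theorem \ref{thm:method} applies again.
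\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Q}]
Let $X\subset\CP^6_\Q$ be the quartic with affine equation
\begin{equation}\label{eq:example}
F=2^3\cdot5\,(D_3-3^6G_3)+3^7\cdot5\,(D_2+4G_2)+2^3\cdot3^7\,(1+x_1^4+\dots+x_6^4).
\end{equation}
Its reduction modulo $5$ is the Fermat quartic, and so $X$ is smooth. The polynomial $F/(2^3\cdot5)$ satisfies condition \eqref{item:three} of Theorem \ref{thm:body} for $R=\Z_{(3)}$ and $\epsilon=3$. The polynomial $F/(3^7\cdot5)$ satisfies condition \eqref{item:two} for $R=\Z_{(2)}$ and $\epsilon=2$. Hence $6$ divides $\Tor(X_{\overline\Q})=\Tor(X_\C)$. Both conditions depend only on $F$ modulo $2^3\cdot3^7$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with the prime $3$. Take $(R,\epsilon)=(\Z_{(3)},3)$ in characteristic $0$, and $(R,\epsilon)=(\F_3[[s]],s)$ in characteristic $3$. Since $R$ is infinite, the equations that satisfy the congruence in Theorem \ref{thm:body}\eqref{item:three} are Zariski dense among all quartic equations over $K$. So one of them defines a smooth quartic, both in dimension four and in dimension five. By \eqref{eq:very-general}, $3$ divides $\Tor(X)$.

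It remains to see that $\Tor(X)$ is even. By \cite[Theorem 1.1]{Sch-torsion}, the torsion order of a very general Fano hypersurface of degree $d\geq4$ and dimension $n$ is divisible by every positive integer $m\leq d-\log_2n$ that is invertible in $k$. This covers fourfolds. Fivefolds in characteristic $0$ are covered by Theorem \ref{thm:Q} and \eqref{eq:very-general}.

For fivefolds in characteristic $3$, we apply \eqref{eq:very-general} to the smooth quartic of \cite[Theorem 5.6]{PS}. Its torsion order $e$ is even by the proof given there. Indeed, $e$ kills all zero-cycles of degree zero over all extensions of a field over which $e\cdot\Delta$ decomposes. The proof of \cite[Proposition 3.3]{PS} therefore shows that, after a finite base change, $e$ kills the cokernels of the obstruction maps $\Phi$ of that paper. If $e$ were odd, these maps would be surjective modulo $2$. By \cite[Proposition 4.4]{PS} the same would hold before the base change, contrary to \cite[Proposition 5.7]{PS}.
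\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $N$ be the cokernel of $\CH_0(X)\to\CH_0(X_{k(X)})$. Since $24\cdot\delta_X=0$ in $N$, the class $\delta_X$ vanishes in $N\otimes\Lambda$ if $6\in\Lambda^\times$. If $6\notin\Lambda^\times$, then $\Lambda$ maps onto a field of characteristic $p\in\{2,3\}$, and the vanishing of $\delta_X$ in $N\otimes\Lambda$ would imply its vanishing in $N/p$. However, $\delta_X$ is nonzero in $N/p$ whenever $\Tor(X)$ is finite and divisible by $p$, see \cite[Lemma 2.1]{PS}. This proves the first item.

A unirational parametrization of degree $e$ gives an extension $L/k(X)$ of degree $e$ with $L$ purely transcendental over $k$. Since $\CH_0(X_L)=\CH_0(X)$, the class $\delta_X$ becomes constant over $L$. Pushing forward to $X_{k(X)}$ shows that $e\cdot\delta_X=0$ in $N$. Hence $6$ divides $e$.
\end{proof}

\begin{thebibliography}{BBPZ26}

\bibitem[BBPZ26]{BBPZ}
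C.\ B\"ohning, H.-C.\ Graf von Bothmer, A.\ Pirutka and Z.\ Zhang, {\em Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem[CL17]{CL}
A.\ Chatzistamatiou and M.\ Levine, {\em Torsion orders of complete intersections}, Algebra Number Theory \textbf{11} (2017), 1779--1835.

\bibitem[CR11]{CR}
A.\ Chatzistamatiou and K.\ R\"ulling, {\em Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory \textbf{5} (2011), 693--775.

\bibitem[CTP16]{CTP}
J.-L.\ Colliot-Th\'el\`ene and A.\ Pirutka, {\em Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ \textbf{49} (2016), 371--397.

\bibitem[CM98]{CM}
A.\ Conte and J.\ Murre, {\em On a theorem of Morin on unirationality of the quartic fivefold}, Atti Accad.\ Sci.\ Torino Cl.\ Sci.\ Fis.\ Mat.\ Natur.\ \textbf{132} (1998), 49--59.

\bibitem[Ful98]{fulton}
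W.\ Fulton, {\em Intersection theory}, second edition, Springer, 1998.

\bibitem[HPT18]{HPT}
B.\ Hassett, A.\ Pirutka and Yu.\ Tschinkel, {\em Stable rationality of quadric surface bundles over surfaces}, Acta Math.\ \textbf{220} (2018), 341--365.

\bibitem[Hot26]{hotchkiss}
J.\ Hotchkiss, {\em The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem[KSY16]{KSY}
B.\ Kahn, S.\ Saito and T.\ Yamazaki, {\em Reciprocity sheaves}, with two appendices by K.\ R\"ulling, Compos.\ Math.\ \textbf{152} (2016), 1851--1898.

\bibitem[Kol95]{kollar}
J.\ Koll\'ar, {\em Nonrational hypersurfaces}, J.\ Amer.\ Math.\ Soc.\ \textbf{8} (1995), 241--249.

\bibitem[LS24]{LS}
J.\ Lange and S.\ Schreieder, {\em On the rationality problem for low degree hypersurfaces}, arXiv:2409.12834.

\bibitem[LZ25]{LZ}
J.\ Lange and G.\ Zhang, {\em Torsion order and irrationality of complete intersections}, arXiv:2510.24258.

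\bibitem[LX26]{LX}
J.\ Liang and S.\ Xu, {\em Decompositions of the diagonal of complete intersections in products of projective spaces}, arXiv:2611.18966.

\bibitem[NO22]{NO}
J.\ Nicaise and J.C.\ Ottem, {\em Tropical degenerations and stable rationality}, Duke Math.\ J.\ \textbf{171} (2022), 3023--3075.

\bibitem[Ott26]{ottem}
J.C.\ Ottem, {\em Very general quartic sixfolds are not stably rational}, arXiv:2609.10231.

\bibitem[PS23]{PS}
N.\ Pavic and S.\ Schreieder, {\em The diagonal of quartic fivefolds}, arXiv:2106.04539, version of January 10, 2023.

\bibitem[Sch19]{Sch-JAMS}
S.\ Schreieder, {\em Stably irrational hypersurfaces of small slopes}, J.\ Amer.\ Math.\ Soc.\ \textbf{32} (2019), 1171--1199.

\bibitem[Sch21]{Sch-torsion}
S.\ Schreieder, {\em Torsion orders of Fano hypersurfaces}, Algebra Number Theory \textbf{15} (2021), 241--270.

\bibitem[Tem16]{temkin}
M.\ Temkin, {\em Metrization of differential pluriforms on Berkovich analytic spaces}, in: Nonarchimedean and Tropical Geometry, Simons Symposia, Springer, 2016, 195--285.

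\bibitem[Tot16]{totaro}
B.\ Totaro, {\em Hypersurfaces that are not stably rational}, J.\ Amer.\ Math.\ Soc.\ \textbf{29} (2016), 883--891.

\bibitem[Voi15]{voisin}
C.\ Voisin, {\em Unirational threefolds with no universal codimension 2 cycle}, Invent.\ Math.\ \textbf{201} (2015), 207--237.

\end{thebibliography}
\end{document}
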